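# The critical logarithm in Littlewood's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the pairs $(\alpha,\beta)$ with $\liminf_{q\to\infty} q\log q\,\langle q\alpha\rangle\langle q\beta\rangle>0$ form a set of Hausdorff dimension $2$, as conjectured by Badziahin and Velani. The logarithm is optimal: if it is replaced by any function that is $o(\log q)$, the dimension is at most $3/2$. We prove the corresponding results for matrices of every size and for the mixed ($p$-adic) Littlewood problem.

## 1. Introduction

Write $\langle x\rangle$ for the distance from $x$ to $\mathbb Z$, and put
$$\mathrm{Mad}^\lambda=\{(\alpha,\beta)\in\mathbb R^2:\ \liminf_{q\to\infty}q(\log q)^\lambda\langle q\alpha\rangle\langle q\beta\rangle>0\}.$$
Littlewood's conjecture says that $\mathrm{Mad}^0=\varnothing$.

For the mixed problem, let $\mathcal D=\{1=D_0<D_1<\cdots\}$ be integers with $D_i\mid D_{i+1}$. Let $|q|_{\mathcal D}=\min\{1/D: D\in\mathcal D,\ D\mid q\}$, and put
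$$\mathrm{Mad}^\lambda_{\mathcal D}=\{\alpha\in\mathbb R:\ \liminf_{q\to\infty}q(\log q)^\lambda|q|_{\mathcal D}\langle q\alpha\rangle>0\}.$$
The choice $D_i=p^i$ gives the $p$-adic problem.

Badziahin and Velani [BV, statements L2 and ML2] conjectured that both sets have full dimension at $\lambda=1$. They also pointed out that it was not known whether either dimension is less than full for any $0<\lambda<1$, where in the mixed case the ratios $D_{i+1}/D_i$ are assumed bounded.

### Previous results

- Bugeaud and Moshchevitin [BM] proved $\dim\mathrm{Mad}^2=2$.
- Badziahin [B] obtained full dimension with the factor $\log q\log\log q$. Badziahin and Velani [BV] had obtained the same factor in the mixed problem.
- Fregoli and Kleinbock [FK] obtained full dimension with the factor $(\log q)^{m-1}\log\log q$ for vectors in $\mathbb R^m$, and for the dual linear forms.
- For general $m\times n$ matrices, Fregoli [F] proved existence with the logarithm raised to the power $m+n-1$.
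- At $\lambda=0$ the dimension is zero, by Einsiedler, Katok and Lindenstrauss [EKL], and by Einsiedler and Kleinbock [EK] in the $p$-adic case.

To my knowledge, neither $\mathrm{Mad}^1$ nor its $p$-adic analogue was known to be nonempty.

### New results

For a real $m\times n$ matrix $A$ and $q\in\mathbb Z^n\setminus\{0\}$, put
$$d=m+n,\qquad \Pi(q)=\prod_j\max(1,|q_j|),\qquad P_A(q)=\Pi(q)\prod_{i=1}^m\langle (Aq)_i\rangle .$$
We write $\dim$ for Hausdorff dimension and $\dim_P$ for packing dimension, so $\dim\le\dim_P$.

**Theorem A.** *Let $d\ge3$.*

1. *The set of $A$ satisfying*
$$\inf_{q\ne0}\ (\log e|q|)^{d-2}P_A(q)>0\tag{1}$$
*has Hausdorff dimension $mn$ in every nonempty open set. This remains true if (1) is required for both $A$ and its transpose.*
2. *The set of $A$ with $(\log|q|)^{d-2}P_A(q)\to\infty$ as $|q|\to\infty$ has packing dimension at most $mn-\frac12$.*

**Theorem B.**

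1. *For every $\mathcal D$, we have $\dim\mathrm{Mad}^1_{\mathcal D}=1$.*
2. *If $D_{i+1}/D_i$ is bounded, the set of $\alpha$ with $q\log q\,|q|_{\mathcal D}\langle q\alpha\rangle\to\infty$ has packing dimension at most $\frac34$.*

Taking $(m,n)=(2,1)$ gives
$$\dim \mathrm{Mad}^\lambda=2\quad(\lambda\ge1),\qquad \dim \mathrm{Mad}^\lambda\le\tfrac32\quad(\lambda<1).$$
Thus L2 and ML2 hold, and both questions about $\lambda<1$ are answered. We do not prove the stronger conjectures of [BV] that the sets with $\lambda<1$ are empty or have dimension zero. Nor do we treat individual vertical lines, as [B] does.

### The method

The method has features in common with the percentage strategy of Broderick, Fishman and Simmons [BFS, Theorem 4.1]. They sort obstacles into windows according to their largest expansion rate, and treat each obstacle along its most expanded direction. They then attack a whole window at once, gaining a fixed percentage at each move. A window with $N$ obstacles takes about $\log N$ moves. In Littlewood's problem a window contains about $\log q$ families of obstacles, so this cost corresponds to the unwanted factor $\log\log q$.

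We also use windows and the most expanded direction, but a different quantity drops by a fixed percentage. The most expanded direction determines a copy of $\mathrm{SL}_2(\mathbb R)$. All obstacles in a window that share this direction fit into one small subset of a homogeneous space. The surviving points define a density on that space. By the spectral gap, each move reduces the normalized $L^2$ norm of this density by a fixed percentage, up to an additive constant, *whichever half of the survivors is discarded*. Hence only the measure of a window matters, and the number of obstacles in it does not.

The $L^2$ argument is modelled on the analysis of walks on expanders [AKS]. Tracking only the total mass of the survivors is familiar from [PS] and [BV]. The passage to lattices is a form of Dani's correspondence (compare [FK]), combined with Margulis's thickening device.

Implied constants depend only on $m,n$ unless indicated. We write $|S|$ for Lebesgue measure, $|v|$ for the Euclidean norm, and $\|\cdot\|$ for the operator norm of a matrix.

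## 2. The homogeneous space

In Sections 2 and 3 we allow $m=n=1$. Split $\mathbb R^d=\mathbb R^{m-1}\oplus\mathbb R^2\oplus\mathbb R^{n-1}$, and let $H$ be the group of matrices
$$h(g,X,Y,Z)=\begin{pmatrix}I&X&Z\\0&g&Y\\0&0&I\end{pmatrix},\qquad g\in \mathrm{SL}_2(\mathbb R).$$
It is unimodular, with Haar measure $\mathrm{vol}=dg\,dX\,dY\,dZ$. We identify $\mathrm{SL}_2(\mathbb R)$ with the subgroup $X=Y=Z=0$. Put $K=\mathrm{SO}(2)$ and
$$a_Q=\begin{pmatrix}Q&0\\0&Q^{-1}\end{pmatrix}\in \mathrm{SL}_2(\mathbb R),\qquad u_A=\begin{pmatrix}I_m&A\\0&I_n\end{pmatrix}\in H .$$

We use two kinds of lattice $\Gamma<H$:

- **Case I:** $\Gamma=H(\mathbb Z)$.
- **Case II:** $m=n=1$ and $\Gamma=\Gamma_0(N)$, the matrices in $\mathrm{SL}_2(\mathbb Z)$ with lower left entry divisible by $N$.

Let $\mu$ be the invariant probability measure on $\mathcal Y=H/\Gamma$. Norms $\|\cdot\|_p$ refer to $\mu$. No implied constant depends on $N$.

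In Case I, a $\mu$-random point is represented by
$$h(g,X,gW,Z),\tag{2}$$
where $g$ is random in a fundamental domain for $\mathrm{SL}_2(\mathbb Z)$ and, independently, the entries of $X,W,Z$ are independent and uniform in $[0,1)$. The associated lattice $h\mathbb Z^d$ consists of the vectors
$$\big(p'+Xv+Zw,\ \ g(v+Ww),\ \ w\big),\qquad (p',v,w)\in\mathbb Z^{m-1}\times\mathbb Z^2\times\mathbb Z^{n-1}.\tag{3}$$

We use the following standard results. Here $L^2_0$ denotes the functions of mean zero, and $R\geq2$.

**(F1)** A unitary representation of $\mathrm{SL}_2(\mathbb R)\ltimes\mathbb R^2$ without nonzero $\mathbb R^2$-fixed vectors is tempered on $\mathrm{SL}_2(\mathbb R)$ [HT, Ch. V, §3.3]. The representation $L^2_0(\mathrm{SL}_2(\mathbb R)/\mathrm{SL}_2(\mathbb Z))$ is also tempered, since the modular surface has no Laplace spectrum in $(0,\frac14)$. In a tempered representation, matrix coefficients of $K$-fixed unit vectors at $a_R$ are $O(R^{-1}\log R)$ [CHH].

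**(F2)** In $L^2_0(\mathrm{SL}_2(\mathbb R)/\Gamma_0(N))$, these coefficients are $O(R^{-1/2})$, uniformly in $N$. This is Selberg's bound $\lambda_1\ge3/16$ [Se].

**(F3)** The mean number of nonzero vectors of a random unimodular planar lattice in a Borel set equals the area of that set [Si]. For $\rho<1$, the probability of having a nonzero vector of length at most $\rho$ is $3\rho^2/\pi$.

**(F4)** Consider the Hecke operator that averages over the sublattices with cyclic quotient of order $t$, rescaled to covolume one. Its norm on $L^2_0$ of the modular surface is $O(t^{-\kappa_0})$ for an absolute constant $\kappa_0>0$ [COU]. This is needed only for Theorem B(2).

Define
$$T_RF(y)=\int_K\int_KF(\kappa' a_R^{-1}\kappa y)\,d\kappa\,d\kappa'.$$

**Lemma 1.** *For $F\in L^2(\mathcal Y)$,*
$$\|T_RF\|_2\le\|F\|_1+\theta(R)\|F\|_2,$$
*where $\theta(R)=CR^{-1}\log R$ in Case I, $\theta(R)=CR^{-1/2}$ in Case II, and $C$ is absolute.*

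*Proof.* It suffices to bound the norm of $T_R$ on $L^2_0$. Case II is (F2). In Case I we show that $L^2_0(\mathcal Y)$ is tempered.

Let $U_1,\dots,U_{m-1}$ be the copies of $\mathbb R^2$ in $H$ given by the rows of $X$. Let $U_m,\dots,U_{d-2}$ be those given by the columns of $Y$. Each generates with $\mathrm{SL}_2(\mathbb R)$ a copy of $\mathrm{SL}_2(\mathbb R)\ltimes\mathbb R^2$. Let $\mathcal H_s\subset L^2_0(\mathcal Y)$ be the space fixed by $U_1,\dots,U_s$. It is $\mathrm{SL}_2(\mathbb R)$-invariant.

In the coordinates (2), the row groups fix $(g,W)$. They translate each row of $(X,Z)$, modulo $1$, by arbitrary vectors $(x,xW)$ with $x\in\mathbb R^2$. For almost every $W$, no nonzero integer vector $(v,w)$ satisfies $v+Ww=0$, so these translations are dense in the torus. Hence functions in $\mathcal H_{m-1}$ do not depend on $(X,Z)$. In particular, they are fixed by the central subgroup $\{h(I,0,0,Z)\}$.

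The row groups commute, and all commutators among the $U_s$ lie in this central subgroup. It follows that $U_s$ preserves $\mathcal H_{s-1}$ for every $s$. By (F1), each $\mathcal H_{s-1}\ominus\mathcal H_s$ is tempered. The remaining space $\mathcal H_{d-2}$ is $L_0^2(\mathrm{SL}_2(\mathbb R)/\mathrm{SL}_2(\mathbb Z))$, which is tempered too. ∎

## 3. A percentage strategy in $L^2$

For $Q>0$ and a bounded set $S\subset\mathbb R^{m\times n}$, define the open sets
$$V_Q=\{h(g,X,Y,Z):\ \|g\|<2,\ \|X\|<Q^{-1},\ \|Y\|<Q^{-1},\ \|Z\|<Q^{-2}\},$$
$$\Omega_Q(S)=\{x\,a_Qu_A:\ x\in V_Q,\ A\in S\}.$$
The *density of $S$ at scale $Q$* is the bounded function on $\mathcal Y$ given by
$$f_{Q,S}(h\Gamma)=\frac{\operatorname{covol}(\Gamma)}{Q^2}\sum_{\gamma\in\Gamma}\mathbf 1_{\Omega_Q(S)}(h\gamma).$$
It is monotone and subadditive in $S$, and it vanishes outside $\Omega_Q(S)\Gamma$.

All cubes below are closed and parallel to the axes. Let $\nu_Q(S)$ be the least total volume of a cover of $S$ by cubes of side $Q^{-2}$.

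**Lemma 2.** $\|f_{Q,S}\|_1\asymp\nu_Q(S)$.

*Proof.* Unfolding gives $\|f_{Q,S}\|_1=Q^{-2}\mathrm{vol}\,(\Omega_Q(S)a_Q^{-1})$.

Conjugation by $b_Q=\operatorname{diag}(QI_{m-1},I_2,Q^{-1}I_{n-1})$ is an automorphism of $H$ with Jacobian $Q^{2mn-2}$. It takes $V_Q$ to $V_1$, and it takes $a_Qu_Aa_Q^{-1}$ to $u_{Q^2A}$. Thus
$$\|f_{Q,S}\|_1=Q^{-2mn}\,\mathrm{vol}\bigcup_{A'\in Q^2S}V_1u_{A'}.$$
The set $V_1$ is open and relatively compact. Its translates $V_1u_{A'}$ and $V_1u_{A''}$ are disjoint once $\|A'-A''\|$ exceeds a constant. The last volume is therefore comparable to the number of unit cubes needed to cover $Q^2S$. ∎

The next lemma is the main estimate.

**Lemma 3 (one move).** *There is $C_0=C_0(m,n)\geq1$ such that, for all $Q>0$, $R\ge2$ and bounded $S$,*
$$\|f_{RQ,S}\|_2\le C_0\big(\|f_{Q,S}\|_1+\theta(R)\|f_{Q,S}\|_2\big).$$

*Proof.* Define $V_Q^*$, $\Omega^*$ and $f^*$ like $V_Q$, $\Omega_Q(S)$ and $f_{Q,S}$, with $\|g\|<5$ in place of $\|g\|<2$. All three are left $K$-invariant.

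Finitely many left translates of $V_1$ cover $V_1^*$. Conjugating by $b_Q^{-1}$ shows that the same number of left translates of $V_Q$ cover $V_Q^*$. Left translation preserves $\mu$, so
$$\|f^*\|_p\ll\|f_{Q,S}\|_p\qquad(p=1,2).\tag{4}$$

Take $h=x\,a_{RQ}u_A$ with $A\in S$ and $x=h(g,X,Y,Z)\in V_{RQ}$. Some rotation, applied on the left, makes $g$ upper triangular. Let $\kappa\in K$ be within angle $R^{-2}$ of this rotation. Then the lower left entry of $\kappa g$ has absolute value at most $2R^{-2}$. So every entry of $a_R^{-1}\kappa g a_R$ has absolute value at most $2$, and
$$a_R^{-1}\kappa\, x\,a_R=h\big(a_R^{-1}\kappa ga_R,\ Xa_R,\ a_R^{-1}\kappa Y,\ Z\big)\in V_Q^*.$$
Hence $a_R^{-1}\kappa h\in\Omega^*$. These $\kappa$ form a set of Haar probability $1/(\pi R^2)$. We have shown that, for all $h\in H$,
$$\mathbf 1_{\Omega_{RQ}(S)}(h)\le\pi R^2\int_K\mathbf 1_{\Omega^*}(a_R^{-1}\kappa h)\,d\kappa .$$
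Sum over $\Gamma$. The factor $R^2$ cancels against the normalization, giving $f_{RQ,S}\le\pi\,T_Rf^*$. Now apply Lemma 1 and (4). ∎

From now on, $R$ is a power of $2$ large enough that
$$2C_0\theta(R)\le R^{-1/4}\le\tfrac12 .$$
Given $Q_0>0$, put $Q_j=Q_0R^j$. A *chain* is a sequence of nonempty sets $S_0\supset S_1\supset\dots\supset S_{k-1}$ such that

- $S_j$ is a finite union of cubes of side $Q_j^{-2}$ with disjoint interiors;
- $|S_{j}|\ge\frac12|S_{j-1}|$ for $j\geq1$.

There is no restriction on which cubes are discarded. Put $\mathcal E_j=\|f_{Q_j,S_j}\|_2/|S_j|$.

**Proposition 4.** *Let $S_0\supset\dots\supset S_{k-1}$ be a chain and $E\subset S_{k-1}$. Suppose that $\Omega_{Q_k}(E)\Gamma$ lies in a measurable set $\mathcal B\subset\mathcal Y$. Then*
$$\nu_{Q_k}(E)\ll\big(1+R^{-(k-1)/4}\mathcal E_0\big)\,\mu(\mathcal B)^{1/2}\,|S_{k-1}|.$$

*Proof.* By Lemmas 2 and 3, there is $C_1=C_1(m,n)$ with
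$$\|f_{Q_{j+1},S_j}\|_2\le\big(C_1+\tfrac12R^{-1/4}\mathcal E_j\big)|S_j|.\tag{5}$$
Monotonicity and $|S_{j+1}|\ge\frac12|S_j|$ give $\mathcal E_{j+1}\le2C_1+R^{-1/4}\mathcal E_j$. By induction,
$$\mathcal E_j\le4C_1+R^{-j/4}\mathcal E_0.$$
Finally, $f_{Q_k,E}\le\mathbf 1_{\mathcal B}\,f_{Q_k,S_{k-1}}$. Apply Lemma 2, Cauchy–Schwarz, and (5) with $j=k-1$. ∎

Because the discarded cubes are arbitrary, we can also discard a hypothetical efficient cover. This turns a bound on total mass into a bound on dimension.

**Lemma 5.** *Let $S_0$ be a cube of side $Q_0^{-2}$, and let $O_1,O_2,\dots\subset\mathbb R^{m\times n}$. Suppose that, for every $k\geq 1$ and every chain $S_0\supset\dots\supset S_{k-1}$,*
$$3^{mn}\,\nu_{Q_k}(O_k\cap S_{k-1})\le\tfrac14|S_{k-1}|.\tag{6}$$
*Then $F=S_0\setminus\bigcup_kO_k$ has Hausdorff dimension at least $s=mn-\frac{\log2}{2\log R}$.*

*Proof.* Suppose that $F$ has zero $s$-dimensional Hausdorff measure. Then $F\subset\bigcup_{k\ge1}J_k$, where $J_k$ is a union of $n_k$ cubes of side $Q_k^{-2}$ and $\sum n_kQ_k^{-2s}$ is as small as we please. Since $R^{-2(mn-s)}=\frac12$, we can arrange that
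$$3^{mn}\nu_{Q_k}(J_k)\le2^{-k-1}|S_0|\qquad\text{for all }k.$$

Given a chain ending at $S_{k-1}$, subdivide its cubes into cubes of side $Q_k^{-2}$. Let $S_k$ be the union of those that miss $O_k\cup J_k$. Any cube of side $Q_k^{-2}$ meets at most $3^{mn}$ cubes of the subdivision, and $|S_{k-1}|\ge2^{-(k-1)}|S_0|$. So $O_k$ and $J_k$ each remove at most a quarter of $S_{k-1}$, and the chain continues.

By compactness, $\bigcap S_k$ contains a point. This point lies in $F$ and in no $J_k$, a contradiction. ∎

## 4. Proof of Theorem A(1)

We work in Case I. Inside the given open set choose a cube $S_0$ of side $Q_0^{-2}$, where $Q_0\geq1$ is a power of $2$. Fix $R$, and let $\varepsilon>0$ be small.

**The windows.** A *shape of level $k$* is a tuple $(\ell_1,\dots,\ell_m;r_1,\dots,r_n)$ of integer powers of $2$ such that
$$\ell_i\le1\le r_j,\qquad \frac{\max r_j}{\min\ell_i}=Q_k^2,\qquad \prod_i\ell_i\prod_jr_j\le\frac{\varepsilon}{(\log Q_k)^{d-2}}.$$
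We call $\prod\ell_i\prod r_j$ its *volume*. The shape has *type* $(i,j)$ if $\ell_i$ is minimal and $r_j$ is maximal.

Let $O_k$ be the set of $A$ for which there exist a shape of level $k$ and vectors $p\in\mathbb Z^m$, $q\in\mathbb Z^n\setminus\{0\}$ with
$$|p_i+(Aq)_i|\le\ell_i,\qquad|q_j|\le r_j\qquad\text{for all }i,j.\tag{7}$$

**A window has small measure in $\mathcal Y$.** Write $Q=Q_k$, and let $O_k'$ be the part of $O_k$ arising from shapes of type $(m,1)$.

For such a shape, $r_1=Q^2\ell_m$. Each of the other $d-2$ parameters lies in $[Q^{-2},Q^2]$, so it takes $O(\log Q)$ values. Once these parameters are fixed, the possible volumes lie in a geometric progression of ratio $4$. Hence
$$\text{the volumes of all shapes of level $k$ and type $(m,1)$ sum to }O(\varepsilon).\tag{8}$$

Suppose that (7) holds for such a shape, and write $a_Qu_A(p,q)=(z_1,z_2,w)$. Then
$$|z_{1,i}|\le\ell_i\quad(i<m),\qquad|z_2|\ll Q\ell_m,\qquad w=(q_2,\dots,q_n),\qquad |w|\ll Q^2\ell_m .$$
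An element of $V_Q$ sends this vector to $(z_1+Xz_2+Zw,\ gz_2+Yw,\ w)$. We have $|Xz_2+Zw|\ll\ell_m\le\ell_i$ and $|Yw|\ll Q\ell_m$. So the image $(z_1',z_2',w)$ lies in a box of the form
$$|z'_{1,i}|\ll\ell_i\quad(i<m),\qquad|z_2'|\ll Q\ell_m,\qquad|w_{j-1}|\le r_j\quad(j>1).\tag{9}$$
Moreover $(z_2',w)\ne0$, because $q\neq0$.

We compute the mean number of lattice vectors (3) in the box (9) with $(v,w)\ne0$. For each such $(v,w)$, the vector $Xv+Zw$ is uniform modulo $\mathbb Z^{m-1}$ and independent of $(g,W)$. Summation over $p'$ therefore contributes a factor $O(\prod_{i<m}\ell_i)$.

For each fixed $w$, summation over $v$ contributes $O((Q\ell_m)^2)$. For $w\neq0$ this holds because $Ww$ is uniform modulo $\mathbb Z^2$, and for $w=0$ it follows from (F3). There are $O(\prod_{j>1}r_j)$ choices of $w$. The mean number is thus
$$\ll\prod_{i<m}\ell_i\cdot Q^2\ell_m^2\cdot\prod_{j>1}r_j=\prod_i\ell_i\prod_jr_j .$$

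By (8), for every bounded $E\subset O_k'$ the set $\Omega_{Q_k}(E)\Gamma$ has measure $O(\varepsilon)$. For every chain starting at $S_0$, Proposition 4 now gives
$$\nu_{Q_k}(O_k'\cap S_{k-1})\ll_{S_0}\varepsilon^{1/2}|S_{k-1}|.$$

Permuting rows and columns takes chains to chains, so the same bound holds for each of the $mn$ types. Transposition also takes chains to chains. We may therefore add to $O_k$ the corresponding obstacles for the transpose, taking $R$ large enough for both $(m,n)$ and $(n,m)$.

For small $\varepsilon$, condition (6) holds for all $k$. By Lemma 5,
$$\dim\Big(S_0\setminus\bigcup_kO_k\Big)\ge mn-\frac{\log2}{2\log R}.\tag{10}$$

**Points outside the windows satisfy (1).** Let $0<c\le4^{-m}$, and suppose that
$$P_A(q)<\delta:=c\,(\log e|q|)^{-(d-2)}\qquad\text{for some }q\neq0.$$
Choose $\ell_i'\in[\langle(Aq)_i\rangle,\frac12]$ with $\Pi(q)\prod\ell_i'=\delta$. Round $\ell_i'$ and $\max(1,|q_j|)$ up to powers of two, $\ell_i$ and $r_j$. The ratio $J=\max r_j/\min\ell_i$ satisfies $1\le J\le2|q|^{n+1}/\delta$.

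Let $k\ge1$ be least with $Q_k^2\ge J$. Then $Q_k^2\le Q_1^2J$, so
$$\log Q_k\ll_{Q_1}\log(e|q|)\log(1/c).$$
Multiply a largest $r_j$ by $Q_k^2/J$. The new tuple has ratio $Q_k^2$, satisfies (7) for a suitable $p$, and has volume at most
$$2^dQ_1^2\,\delta\ \ll_{Q_1}\ \frac{c\,(\log(1/c))^{d-2}}{(\log Q_k)^{d-2}}.$$
If $c$ is small in terms of $\varepsilon$ and $Q_1$, this tuple is a shape of level $k$, and so $A\in O_k$.

Thus every matrix in the set in (10) satisfies (1), and so does its transpose. Letting $R\to\infty$ completes the proof. ∎

## 5. Proof of Theorem A(2)

When the constant is large, one window fills almost all of $\mathcal Y$. Lemma 3 then forces the survivors to decay exponentially.

**Lemma 6.** *For every $\xi>0$ there is $M$ with the following property. For all large $Q$ there is a set $\mathcal G_Q\subset\mathcal Y$, with $\mu(\mathcal G_Q)\le\xi$, that contains $\Omega_Q(\{A\})\Gamma$ whenever*
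$$P_A(q)\ge M(\log Q)^{-(d-2)}\qquad\text{for all }0<|q|\le Q^2.\tag{11}$$

*Proof.* Use the coordinates (2), and choose $G\ge1$ with $\mu(\|g\|>G)\le\xi/2$. Put
$$T=Q^{1/(n+7)},\qquad\delta=B(\log T)^{-(d-2)},$$
where $B$ is a large constant. For large $Q$ we have $T^{-1}\le\delta\le\frac1{16}$.

Let $w$ range over the integer points of $[1,T]^{n-1}$. If $n=1$, this means the single empty vector, with $\Pi(w)=1$. Note that $\sum_w\Pi(w)^{-1}\asymp(\log T)^{n-1}$. We define a family of events such that, for large $B$, at least one occurs with probability at least $1-\xi/2$.

*Suppose $m\ge2$.* Let $v\in\mathbb Z^2$ range over the primitive vectors with positive entries and $T\le|v|\le T^2$. Put
$$\psi=\frac{\delta}{|v|^2\Pi(w)}\in[T^{-n-4},T^{-2}],$$
and consider the events
$$\psi/2\le\prod_{i<m}\langle(Xv+Zw)_i\rangle\le\psi .$$
Each has probability $\gg\psi(\log T)^{m-2}$. Since $\sum_v|v|^{-2}\asymp\log T$, the probabilities have sum $\gg B$. Distinct vectors $(v,w)$ in our range are linearly independent, so the events are pairwise independent. By Chebyshev's inequality, the probability that none occurs is $O(1/B)$.

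*Suppose $m=1$*, so that $n\ge2$. Put $\rho_w=(\delta/\Pi(w))^{1/2}$. Consider the event that both coordinates of $Ww$ are within $\rho_w$ of integers. These events have probabilities $4\rho_w^2$, with sum $\sigma\asymp B$. The events of nonparallel vectors are independent.

Write a parallel pair as $w=aw_0$, $w'=bw_0$, with $w_0$ integral and $a\ge b\geq1$ coprime. Let $\varphi$ be the convolution of the indicator functions of $[-\rho_w/a,\rho_w/a]$ and $[-\rho_{w'}/b,\rho_{w'}/b]$. It is even and nonincreasing on $[0,\infty)$. Therefore
$$\big|\{y\in\mathbb R/\mathbb Z:\langle ay\rangle\le\rho_w,\ \langle by\rangle\le\rho_{w'}\}\big|=\sum_{l\in\mathbb Z}\varphi\Big(\frac l{ab}\Big)\le4\rho_w\rho_{w'}+\frac{2\rho_w}a .$$
The joint probability is the square of the left side. For any $\zeta>0$, it is thus at most
$$(1+\zeta)\,16\rho_w^2\rho_{w'}^2+O_\zeta(\rho_w^2/a^2).$$
Given $w$ and $a$, there are at most $a$ choices of $b$, and
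$$\sum_w\rho_w^2\sum_{a\mid w}\frac1a\le\delta\sum_{a\ge1}a^{-n}\sum_{w_0}\Pi(w_0)^{-1}\ll\sigma .$$
So the number of events that occur has mean $\sigma$ and second moment at most $(1+\zeta)\sigma^2+O_\zeta(\sigma)$. Take $\zeta$ small and then $B$ large. By Cauchy–Schwarz, some event occurs with probability at least $1-\xi/2$.

*Conclusion in both cases.* Let $\mathcal G_Q$ be the set where $\|g\|>G$ or no event occurs. Take $\rho=|v|$ in the first case and $\rho=\rho_w$ in the second. By (3), every lattice outside $\mathcal G_Q$ contains a vector $z=(z_1,z_2,w)$ with $(z_2,w)\neq0$ and
$$|z_2|\ll G\rho,\qquad T^{-n/2}\le\rho\le T^2,\qquad|z_{1,i}|\ge\tfrac12T^{-n-4},\qquad\rho^2\,\Pi(w)\prod_{i<m}|z_{1,i}|\le\delta .$$

Suppose that this lattice is $x\,a_Qu_A\mathbb Z^d$ with $x\in V_Q$. Write $x^{-1}z=(z_1',z_2',w)=a_Qu_A(p,q)$. The definition of $V_Q$ gives
$$|z_2'|\ll G\rho+T/Q\ll G\rho,\qquad|z_1'-z_1|\ll GT^2/Q=GT^{-n-5}.$$
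For large $Q$ it follows that
$$|p_i+(Aq)_i|\le2|z_{1,i}|\ \ (i<m),\qquad|p_m+(Aq)_m|\ll G\rho/Q,\qquad\max(1,|q_1|)\ll G\rho Q,$$
and $(q_2,\dots,q_n)=w$.

If $q=0$, these bounds force $p_m=0$, and then $(z_2,w)=0$, which is false. Hence $0<|q|\le Q^2$ and $P_A(q)\ll G^2\delta$. This contradicts (11) when $M$ is a sufficiently large multiple of $G^2B$. ∎

Fix $R$, and apply Lemma 6 with $\xi=\theta(R)^2$. Suppose that $(\log|q|)^{d-2}P_A(q)\to\infty$. Then $P_A$ never vanishes, since otherwise it would vanish on all multiples of some $q$. So (11) holds for all large $Q$.

The set in Theorem A(2) is therefore covered by countably many bounded sets $E$, each with a number $Q_0$ such that $\Omega_Q(E)\Gamma\subset\mathcal G_Q$ for all $Q\ge Q_0$.

For such an $E$, put $f_k=f_{Q_k,E}$. This function vanishes outside $\mathcal G_{Q_k}$, so $\|f_k\|_1\le\theta(R)\|f_k\|_2$. Lemma 3 gives
$$\|f_{k+1}\|_2\le2C_0\theta(R)\|f_k\|_2.$$
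By Lemma 2, $\nu_{Q_k}(E)\ll_{E,Q_0}(2C_0\theta(R))^k$. Thus $E$ has upper box dimension at most
$$mn+\frac{\log(2C_0\theta(R))}{2\log R}.$$
This also bounds the packing dimension of the union. As $R\to\infty$, the bound tends to $mn-\frac12$. ∎

## 6. Proof of Theorem B

We work in Case II. For $t\in\mathbb N$, put $\Delta_t=a_{1/\sqrt t}\,\mathbb Z^2$. Direct computation gives
$$a_Qu_\alpha\Delta_t=\Big\{\Big(\frac{Q}{\sqrt t}(p+rt\alpha),\ \frac{\sqrt t}{Q}\,r\Big):p,r\in\mathbb Z\Big\},\qquad a_Qu_\alpha\Delta_{tD}=a_{Q/\sqrt D}\,u_{D\alpha}\Delta_t.\tag{12}$$
If $t\mid N$, then $\Gamma_0(N)$ stabilizes $\Delta_t$. The map $h\Gamma_0(N)\mapsto h\Delta_t$ is equivariant, so it sends $\mu$ to the invariant probability measure on unimodular lattices.

We need one crude bound. If $R^{-1}\le Q\le1$ and $I$ is an interval of length at most $R^2$, then
$$\|f_{Q,I}\|_2\ll_RN.\tag{13}$$
Indeed, an integer translation of $I$ does not change $f_{Q,I}$. We may therefore assume that $\Omega_Q(I)$ lies in a compact set depending only on $R$. The sum over $\Gamma\subset\mathrm{SL}_2(\mathbb Z)$ then has $O_R(1)$ nonzero terms. So $\|f_{Q,I}\|_\infty\ll_R\operatorname{covol}(\Gamma)\ll N^2$, while $\|f_{Q,I}\|_1\ll_R1$. This proves (13).

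### Part 1

Take $S_0=[0,1]$ and $Q_k=R^k$. Let $O_k$ be the set of $\alpha$ such that, for some $D\in\mathcal D$ with $D<Q_k^2$, the lattice $a_{Q_k}u_\alpha\Delta_D$ has a nonzero vector of length at most $\sqrt{\varepsilon/k}$.

Fix a chain $S_0\supset\dots\supset S_{k-1}$. Define the *age* of such a $D$ by
$$\tau(D)=k-\lfloor\log_{R^2}D\rfloor\in[1,k].$$
Group these $D$ into blocks given by $L\le\tau(D)<\frac98L$, where $L=(9/8)^l\le k$ and $l\ge0$.

Consider a nonempty block, with least element $D_*$ and greatest element $ND_*$. Then $N\le R^{2+L/4}$. The block has at most $1+\log_2N\ll_RL$ elements, each of the form $tD_*$ with $t\mid N$. Put $\tau=\tau(D_*)$ and use $\Gamma=\Gamma_0(N)$.

The dilated sets
$$S_j'=D_*\,S_{k-\tau+j}\qquad(0\le j<\tau)$$
form a chain with scales $Q_j'=Q_{k-\tau+j}/\sqrt{D_*}$. Here $R^{-1}<Q_0'\le1$, so $S_0'$ is a union of intervals with lengths in $[1,R^2)$. By (13) and subadditivity, this chain has $\mathcal E_0\ll_RN$. Since $\tau\ge L$, we obtain
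$$R^{-(\tau-1)/4}\mathcal E_0\ll_R1.$$

Let $\mathcal B$ be the set of $h\Gamma$ such that $h\Delta_t$ has a nonzero vector of length at most $2\sqrt{\varepsilon/k}$ for some $tD_*$ in the block. By (F3), $\mu(\mathcal B)\ll_R\varepsilon L/k$.

Let $E$ be the part of $O_k\cap S_{k-1}$ arising from this block. By (12), $\Omega_{Q_\tau'}(D_*E)\Gamma\subset\mathcal B$. Apply Proposition 4 and undo the dilation:
$$\nu_{Q_k}(E)\ll_R(\varepsilon L/k)^{1/2}|S_{k-1}|.$$
The values of $L$ form a geometric progression bounded by $k$. Summing over the blocks gives
$$\nu_{Q_k}(O_k\cap S_{k-1})\ll_R\varepsilon^{1/2}|S_{k-1}|.$$
For small $\varepsilon$, Lemma 5 shows that $[0,1]\setminus\bigcup O_k$ has dimension at least $1-\frac{\log2}{2\log R}$.

It remains to show that this set lies in $\mathrm{Mad}^1_{\mathcal D}$. Write $q=rD$ with $D=|q|_{\mathcal D}^{-1}$. Suppose that
$$q|q|_{\mathcal D}\langle q\alpha\rangle=r\langle rD\alpha\rangle<\delta:=c/\log(eq),\qquad 0<c\le\tfrac14 .$$
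Choose $k\ge1$ with $Q_{k-1}^2\le Dr^2/\delta<Q_k^2$. Then $D<Q_k^2$ and $k\ll\log(eq)\log(1/c)$. By (12), the lattice $a_{Q_k}u_\alpha\Delta_D$ has a nonzero vector of squared length at most
$$2R^2\delta\ll R^2c\log(1/c)/k.$$
If $c$ is small in terms of $R$ and $\varepsilon$, this gives $\alpha\in O_k$, which proves the inclusion. Letting $R\to\infty$ proves Part 1. ∎

### Part 2

Suppose that $D_{i+1}/D_i\le b$. Fix $R$ and $0<\eta<1$, put $Q_k=R^k$, and let $M$ be large in terms of $R,\eta,b$. By periodicity and countable decomposition, as in Section 5, it suffices to consider a set $E\subset[0,1]$ such that, for all large $k$,
$$q|q|_{\mathcal D}\langle q\alpha\rangle\ge M/\log Q_k\qquad(\alpha\in E,\ 1\le q\le Q_k^2).\tag{14}$$

Fix a large $k$. Let $N$ be the largest element of $\mathcal D$ not exceeding $Q_k^\eta$. Put $\Gamma=\Gamma_0(N)$ and $\rho^2=M/(3\log Q_k)<\frac14$. For $t\in\mathcal D$ with $t\le N$, consider the event that $h\Delta_t$ has a nonzero vector of length at most $\rho$. There are at least $\eta\log Q_k/\log b$ such events, each of probability $3\rho^2/\pi$.

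For $t<t'$, the pair $(h\Delta_t,h\Delta_{t'})$ is distributed as a random lattice together with a uniformly chosen sublattice, rescaled, with cyclic quotient of order $t'/t$. This holds because $\mathrm{SL}_2(\mathbb R)$ acts transitively on such pairs. By (F4), the events for $D_i$ and $D_{i'}$ have covariance $O(\rho^2\,2^{-\kappa_0|i-i'|})$.

The number of events that occur thus has variance at most a constant times its mean. By Chebyshev's inequality, the set $\mathcal G$ where none occurs has measure $O(\log b/(\eta M))$. We choose $M$ so that $\mu(\mathcal G)\le\theta(R)^2$.

We claim that $\Omega_{Q_j}(E)\Gamma\subset\mathcal G$ for $\eta k\le j\le k$. Otherwise some lattice $a_{Q_j}u_\alpha\Delta_t$, with $\alpha\in E$, $t\in\mathcal D$ and $t\leq N$, has a nonzero vector of length at most $2\rho<1$. Write this vector as in (12). Since $Q_j\ge\sqrt t$, we have $r\ne0$. Then $q=t|r|\le Q_k^2$, and multiplying the two coordinates gives
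$$q|q|_{\mathcal D}\langle q\alpha\rangle\le|r|\,|p+rt\alpha|\le2\rho^2,$$
contrary to (14). This proves the claim.

Put $f_j=f_{Q_j,E}$. By (13), $\|f_0\|_2\ll_RR^{\eta k}$. Lemma 3 always gives $\|f_{j+1}\|_2\le2C_0\|f_j\|_2$. For $\eta k\le j<k$, the claim improves the factor to $2C_0\theta(R)$. Therefore
$$\nu_{Q_k}(E)\ll_R\big(2C_0R^\eta\,\theta(R)^{1-\eta}\big)^k .$$
So $E$ has upper box dimension at most
$$1+\frac{\log\big(2C_0R^\eta\theta(R)^{1-\eta}\big)}{2\log R}.$$
This also bounds the packing dimension of the set in Part 2. As $R\to\infty$, the bound tends to $\frac34+\frac34\eta$. Letting $\eta\to0$ completes the proof. ∎
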